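\documentclass[leqno,12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\ff}{\mathbf f}
\newcommand{\oo}{\mathfrak o}
\newcommand{\GG}{\mathsf G}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Spherical subgroups of finite groups of Lie type]
{Classification of spherical subgroups of finite groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
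We extend Luna's classification by spherical systems to finite groups of Lie type in large characteristic.
Let $\GG$ be a simply connected semisimple group over $\F_q$, with $q=p^e$.
There is a constant $C$, depending on the rank of $\GG$ but not on $e$, with the following property.
Every subgroup of $\GG(\F_q)$ with an orbit containing more than a proportion $C/p$ of the flags lies between
$O^{p'}(K(\F_p))$ and $K(\F_p)$, for a canonical spherical subgroup $K$ of the Weil restriction of $\GG$ to $\F_p$.
Up to boundedly many forms, the groups $K$ are classified by the Frobenius-invariant spherical systems on $e$ copies of the Dynkin diagram.
This applies in particular to all Gelfand pairs $(\GG(\F_q),H)$ with $p$ large.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A subgroup of a complex semisimple group is spherical if it has a dense orbit on the flag variety.
The classical examples are the symmetric subgroups, whose compactifications \cite{DP} led to the notion of wonderful variety.
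Luna \cite{Lu} encoded a wonderful variety by a spherical system, a small amount of data drawn on the Dynkin diagram.
He conjectured that this invariant is complete and that every system occurs, and he proved it in type $\mathsf A$.
Bravi and Cupit-Foutou \cite{BCF} treated the strict systems for all groups.
The conjecture is now a theorem. Uniqueness is due to Losev \cite{Lo}, and existence to Bravi and Pezzini \cite{BP} and to Cupit-Foutou \cite{CF}.

In positive characteristic, Frobenius twists produce new subgroups.
Knop determined the possible spherical roots and introduced $p$-spherical systems \cite{Kn14a,Kn14b}.
Reductive spherical subgroups are studied by Knop and R\"ohrle in \cite{KR15,KR26}.

A finite group of Lie type $\Gamma=\GG(\F_q)$ also acts on a set of flags, and one may ask which subgroups have an orbit containing a sizeable proportion of them.
The extreme case of a single orbit was settled by Seitz \cite{Se}.
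The class also contains every subgroup $H$ for which $\C[\Gamma/H]$ is multiplicity free.
Such Gelfand pairs have been studied mainly when $H$ is maximal or symmetric, \textit{see} for instance \cite{ILS}.
In the other direction, Aizenbud and Avni \cite{AA} bound the multiplicities for subgroups obtained from a fixed spherical subgroup.

An abstract subgroup of $\Gamma$ need not be obtained in that way.
In $SL_2(q)$ one finds $SL_2(q^{1/2})$, $SL_2(q^{1/3})$, and one solvable subgroup for each subfield of $\F_q$.

In this paper we show that Luna's systems nevertheless account for all these subgroups, once $p$ is large in terms of the rank.
One has to draw them on $e$ copies of the Dynkin diagram, where $q=p^e$, and require invariance under the rotation induced by Frobenius.
No new spherical root and no new axiom is needed.
Subfields and Frobenius twists appear as roots or colours joining different copies.
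The precise result is Theorem~\ref{main}.
It applies to every subgroup with an orbit of density greater than $C/p$, and this order of magnitude is optimal.

For fixed $e$, a statement of this kind can be approached through Nori's theorem \cite{No} and reduction modulo large primes.
The structure theorem of Larsen and Pink \cite{LP} is uniform in $e$, but it does not say which subgroups have large orbits.
Uniformity in $e$ is the main difficulty here, because the Weil restriction of $\GG$ to $\F_p$ has unbounded rank.
We deal with it by working with the equations of the colours instead of the subgroups.
Using Luna's localisation, we show that these equations can be recognised, compared and reduced modulo $p$ by looking at six copies of the diagram at a time.

\smallbreak\noindent\textbf{Organisation of the paper.}
Section~\ref{subgroups} introduces the subgroups to be classified, and Section~\ref{systems} the combinatorial objects.
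Section~\ref{dictionary} expresses the complex theory in terms of equations of colours.
The classification is stated in Section~\ref{classification}, where the list for $SL_2(q)$ is worked out.
The proofs occupy Section~\ref{proofs}.
The appendix contains the facts on finite linear groups that we need.

\smallbreak\noindent\textbf{Main notation.}
We fix an integer $r$ and put $k=\overline{\F}_p$.
The letter $G$ denotes a finite product $\prod_{i\in I}G_i$, over $\C$ or $k$, of simply connected semisimple groups of rank at most $r$.
We call the $G_i$ the \textit{blocks} of $G$. Their number is arbitrary.
The groups are pinned, hence defined over $\Z$.
We write $B=TU$ for the Borel subgroup, $U^-$ for the opposite of $U$, $S$ for the set of simple roots and $\Lambda$ for the weight lattice.
For $J\subset I$, with complement $J^c$, we put $G_J=\prod_{i\in J}G_i$ and define $B_J,T_J,U_J,S_J$ likewise.
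For a finite group $H$, the subgroup generated by the $p$-elements is $O^{p'}(H)$.

Unless other parameters are mentioned, ``bounded'' and ``$p$ large'' refer to constants depending only on $r$.

\section{Spherical subgroups}\label{subgroups}

\subsection{Definitions}
For a dominant weight $\lambda$, let $E(\lambda)$ be the space of regular functions $f$ on $G$ with $f(bx)=\lambda(b)^{-1}f(x)$ for $b\in B$.
The group $G$ acts on $E(\lambda)$, and on the flag variety $B\backslash G$, by right translations.
Non-zero elements of $E(\lambda)$ are equations of effective divisors in $B\backslash G$.
Their \textit{level} is $\max_{\alpha\in S}\langle\alpha^\vee,\lambda\rangle$.

Let $H$ be any subgroup of $G$, not necessarily closed.
An \textit{$H$-function} is an eigenvector of $H$ in some $E(\lambda)$.
It is \textit{prime} if it is non-constant and is not a product of two non-constant $H$-functions.
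The coordinate ring of $G$ is factorial and its units are constant.
Hence a prime $H$-function is the product of one $H$-orbit of irreducible factors, all of the same weight.
Every $H$-function is, uniquely up to scalars, a product of primes, and their levels do not exceed its own.

We say that $H$ is \textit{multiplicity free up to level $d$} if two $H$-functions of level at most $d$, with the same weight and the same character of $H$, are always proportional.
A subgroup with a dense orbit on $B\backslash G$ has this property for all $d$ (\textit{compare} \cite{VK}).

\begin{definition}
A \textit{Luna subgroup} of $G$ is a subgroup which has a dense orbit on $B\backslash G$ and is the common stabiliser of a family of effective divisors of level at most $2$.
\end{definition}

All stabilisers are taken with their reduced structure.

Over $\C$, the prime $H$-functions of a spherical subgroup $H$ are the equations of the colours of $G/H$, and their product has level at most $2$.
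The common stabiliser of these divisors is the spherical closure of $H$, which has the same prime functions (\cite[\S6]{Lu}, \cite[\S2.4]{BL}).
So the complex Luna subgroups are the spherically closed subgroups.
They are wonderful by \cite[Corollary~7.6]{Kn96}.

\subsection{Finite groups}\label{finite}
Let $\GG$ be a simply connected semisimple group of rank at most $r$ over $\F_q$, with $q=p^e$. It need not be split.
Let $G$ be its Weil restriction to $\F_p$, viewed over $k$, with Frobenius map $F$.
The blocks of $G$ are the $e$ Frobenius twists of $\GG$. They are permuted cyclically by $F$, and
\[
\Gamma:=\GG(\F_q)=G^F .
\]
We choose the pinning to be $F$-stable, and denote by $\tau$ the automorphism of the Dynkin diagram of $G$ induced by $F$.

The \textit{flags} of $\Gamma$ are the points of $\mathcal F=B^F\backslash\Gamma=(B\backslash G)^F$.
The \textit{density} of a subset $Y\subset\mathcal F$ is $|Y|/|\mathcal F|$.
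For a subgroup $H\subset\Gamma$, let $\delta(H)$ be the largest density of an $H$-orbit.

\subsection{Gelfand pairs}
Let $W$ be the Weyl group of $\GG$.
The module $\C[\mathcal F]$ has length at most $|W|$, because its endomorphism algebra has dimension at most $|W|$.
If all multiplicities in $\C[\Gamma/H]$ are at most $m$, then $H$ has at most $m|W|$ orbits on $\mathcal F$. Therefore
\begin{equation}\label{gelfand}
\delta(H)\geq 1/(m|W|).
\end{equation}

\section{Spherical systems}\label{systems}

\subsection{Luna's classification}
We use spherical systems in the sense of \cite[\S2.1]{Lu} and \cite{BL}, for the adjoint group of $G$.
We keep the full set of colours as part of the data.
A system is thus a quadruple $\Sy=(\Delta,\omega,\Sigma,c)$, where $\Delta$ is the set of colours, $\Sigma$ is the linearly independent set of spherical roots, and $c\colon\Delta\times\Sigma\to\Z$ is the Cartan pairing.
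The weight $\omega_D$ is the sum of the fundamental weights of the simple roots moving $D$. It is doubled if $D$ is moved by a root $\alpha$ with $2\alpha\in\Sigma$.
The simple roots moving no colour form the set traditionally called $S^p$; this superscript is unrelated to the characteristic.

We shall use the following standard properties.
A given $G$ has finitely many systems, and $\sum_D\omega_D$ has level at most $2$.
A spherical root has connected support, unless it is a sum $\alpha+\alpha'$ of orthogonal simple roots. In that case
\begin{equation}\label{sigma2}
\langle\alpha^\vee,\gamma\rangle=\langle\alpha'^\vee,\gamma\rangle\quad\text{for all }\gamma\in\Sigma .
\end{equation}

A system is spherically closed if there is no $\sigma\in\Sigma\setminus S$ such that $2\sigma$ is a spherical root compatible with $S^p$.
\textit{From now on, all systems are spherically closed.}

\begin{theorem}[\cite{Lo,BP,CF}]\label{luna}
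Over $\C$, the conjugacy classes of Luna subgroups $K\subset G$ correspond bijectively to the isomorphism classes of spherical systems.
Every permutation of the colours of $G/K$ preserving $\omega$ and $c$ is induced by an element of $N_G(K)$.
\end{theorem}

The last assertion follows from \cite[Theorem~2]{Lo}. The equation of a colour $D$ lies in $E(\omega_D)$.

\subsection{Systems on many blocks}
For $J\subset I$, the \textit{localisation} $\Sy_J$ is the following system for $G_J$.
Its set of colours $\Delta_J$ consists of the $D$ with $\omega_D|_{T_J}\neq0$.
Its set of roots $\Sigma_J$ consists of the $\sigma\in\Sigma$ with support in $S_J$.
The maps $\omega$ and $c$ are restricted.

The same definition applies to any quadruple in which the $\omega_D$ are non-zero and each $\sigma$ is supported on at most two blocks.

\begin{lemma}\label{locality}
Such a quadruple is determined by its localisations with $|J|\leq3$.
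It is a spherical system if all its localisations with $|J|\leq5$ are.
\end{lemma}

\begin{proof}
To read $c(D,\sigma)$ one needs the blocks supporting $\sigma$ and one block on which $\omega_D\neq0$.
The type of a simple root, and the set of colours it moves, can be read in its own block.
Given these, each of Luna's axioms concerns at most one colour and two simple or spherical roots.
So do the rules defining the full set of colours, and the condition of spherical closedness.
Each condition therefore involves at most five blocks.
\end{proof}

Put $T_\Sigma=\bigcap_{\sigma\in\Sigma}\ker\sigma\subset T$.
Let $B_\Sy$ be the product of $T_\Sigma$ with the standard maximal unipotent subgroup of the Levi subgroup defined by $S^p$.

\begin{lemma}\label{torsion}
There is an integer $\kappa\geq1$, depending only on $r$, which annihilates the torsion of $\Lambda/\Z\Sigma$.
For every $J$, the projection $B_\Sy\to B_{\Sy_J}$ is surjective.
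\end{lemma}

\begin{proof}
Let $S'_i$ be the set of simple roots $\alpha$ of $G_i$ such that $\alpha+\alpha'\in\Sigma$ for some $\alpha'$ in another block.
By \eqref{sigma2}, the root $\alpha'$ is unique, and $\alpha$ is orthogonal to $\Sigma_{\{i\}}$.
Hence the non-zero components in the block $i$ of the elements of $\Sigma$ are distinct, and they form the linearly independent set $\Sigma_{\{i\}}\cup S'_i$.

There are finitely many possibilities for this set.
So if $\sum a_\sigma\sigma\in\Lambda$ with $a_\sigma\in\Q$, the denominators of the $a_\sigma$ are bounded.
It also follows that the restrictions to $T_{J^c}$ of the elements of $\Sigma\setminus\Sigma_J$ are linearly independent. This gives the surjectivity.
\end{proof}

\subsection{Periodic systems}
Let $G$ and $\tau$ be as in Section~\ref{finite}.

\begin{definition}
A \textit{periodic spherical system} is a system $\Sy$ for $G$ with $\tau\Sigma=\Sigma$, together with a permutation $F$ of $\Delta$ such that
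\[
\omega_{FD}=\tau\omega_D,\qquad c(FD,\tau\sigma)=c(D,\sigma).
\]
\end{definition}

\section{A dictionary for equations of colours}\label{dictionary}

\subsection{Arrangements}
An \textit{arrangement} on $G$ is a finite family $\ff=(f_D)_{D\in\Delta}$ of non-constant functions $f_D\in E(\omega_D)$, each taken up to a scalar.
The group $G$ acts on arrangements by right translations.
Let $\Omega(\ff)\subset G$ be the open set where no $f_D$ vanishes.

If $1\in\Omega(\ff)$, we call $\ff$ \textit{pointed} and normalise it by $f_D(1)=1$.
On pointed arrangements, $b\in B$ acts by $f_D(x)\mapsto f_D(b^{-1}xb)$.
A pointed arrangement is \textit{balanced} if the restriction of $\prod_D f_D$ to $U^-$ has a critical point at $1$.

\subsection{Localisation}
For $J\subset I$ and $g\in\Omega(\ff)$, define a pointed arrangement on $G_J$ by
\[
\ff_{J,g}=\bigl(x\mapsto f_D(xg)/f_D(g)\bigr)_{D\in\Delta_J}.
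\]
The functions $f_D$ with $D\notin\Delta_J$ are $G_J$-invariant.
A pointed arrangement is balanced exactly when all the $\ff_{\{i\},1}$ are.

Over $\C$, let $Z_\Sy\subset\prod_DE(\omega_D)$ be the set of pointed arrangements which consist of the equations of the colours of a Luna subgroup with system $\Sy$, labelled accordingly by $\Delta$.
Different systems with the same $(\Delta,\omega)$ give disjoint sets.

\begin{proposition}\label{complex}
Over $\C$, the set $Z_\Sy$ is a smooth non-empty locally closed subvariety defined over $\Q$. It has the following properties.
\begin{enumerate}
\item[(i)] If $\ff\in Z_\Sy$, $g\in\Omega(\ff)$ and $J\subset I$, then $\ff_{J,g}\in Z_{\Sy_J}$.
\item[(ii)] Every $U$-orbit in $Z_\Sy$ contains a balanced point. The balanced points form one $T$-orbit, and each has stabiliser $B_\Sy$ in $B$.
\item[(iii)] The map $\ff\mapsto(\ff_{J,1})_{|J|\leq2}$ is a closed immersion of $Z_\Sy$ into $\prod_JZ_{\Sy_J}$. Its image consists of all families compatible with localisation. If $I=\{i,j\}$, the map $Z_\Sy\to Z_{\Sy_{\{i\}}}\times Z_{\Sy_{\{j\}}}$ is smooth and surjective.
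\item[(iv)] For $\ff\in Z_\Sy$, the function $\prod_Df_D$ is squarefree. The stabiliser of $\ff$ permutes the irreducible factors of each $f_D$ transitively.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\ff\in Z_\Sy$ have stabiliser $K$. Then $\Omega(\ff)=BK$.
By Theorem~\ref{luna}, the set $Z_\Sy$ is non-empty and is a single $B$-orbit.
It is stable under the automorphisms of $\C$, hence defined over $\Q$.
Assertion (iv) says that the $f_D$ are distinct prime $K$-functions.

(i) Let $X$ be the wonderful embedding of $G/K$, and $X'\subset X$ its localisation at $S_J$.
By \cite[\S3.2]{Lu}, $X'$ is a wonderful $G_J$-variety with system $\Sy_J$, whose colours are cut out by those in $\Delta_J$.
For a suitable one-parameter subgroup $\gamma$ of $T_{J^c}$, the point $y=\lim_{t\to0}\gamma(t)gK$ lies in the open $B_J$-orbit of $X'$.
The colours of $X$ are $\gamma$-stable, and $\gamma$ commutes with $G_J$.
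So their pull-backs under the orbit maps $G_J\to X$ through $gK$ and through $y$ coincide.

(ii) We follow the form of the local structure theorem given in \cite{Kn94}.
Let $P=P^uL$ be the parabolic subgroup defined by $S^p$. Put $\varphi=\prod f_D$ and $\lambda=\sum\omega_D$.
The linear form $d\varphi_1$ restricts to $-\lambda$ on $\Lie P$.
Since $\lambda$ is regular for $P$, the group $P^u$ acts simply transitively on the linear forms with this restriction.
Hence $\ff$ has a unique balanced translate under $P^u$.

Suppose $\ff$ is balanced. Then $P\cap K$ fixes $d\varphi_1$, so it lies in $L$.
By the local structure theorem \cite{BLV}, it contains $(L,L)$, and $L/(P\cap K)$ is the torus with character group $\Z\Sigma$.
Thus $B\cap K=B_\Sy$, and $(u,t)\mapsto ut\cdot\ff$ is an isomorphism
\[
P^u\times T/T_\Sigma\cong P^u\times\mathbb G_m^{\Sigma}\longrightarrow Z_\Sy .
\]
The balanced points are those with $u=1$.

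(iii) Use $\ff$ and the $\ff_{J,1}$ as base points.
In the resulting coordinates, localisation is the projection $P^u\times\mathbb G_m^\Sigma\to P^u_J\times\mathbb G_m^{\Sigma_J}$.
Now $P^u$ is a product over the blocks, and each spherical root is supported on at most two blocks. The assertion follows.
\end{proof}

\subsection{Reduction modulo $p$}\label{reduction}
There are finitely many pairs $(G,\Sy)$ with at most six blocks.
We spread out the corresponding varieties $Z_\Sy$ to smooth locally closed subschemes of $\prod_D E(\omega_D)$ over $\Z[1/N_0]$, compatibly with isomorphisms of pinned groups.
We choose $N_0$, depending only on $r$, so that the following hold:
\begin{itemize}
\item[--] these schemes have non-empty fibres and remain disjoint;
\item[--] assertions (i) and (iii) of Proposition~\ref{complex} hold over $\Z[1/N_0]$;
\item[--] assertions (ii) and (iv) hold over $k$ when $p\nmid N_0$.
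\end{itemize}
For the last point, note that (ii) and (iv) are first order statements about the ground field. Indeed, the factors of $f_D$ lie in finitely many spaces $E(\mu)$.
From now on $p\nmid N_0$.

\begin{definition}
Let $G$ have any number of blocks. An arrangement $\ff$ over $k$ is \textit{locally wonderful} if, whenever $g\in\Omega(\ff)$ and $|J|\leq6$, the localisation $\ff_{J,g}$ lies in $Z_{\Sy'}(k)$ for some system $\Sy'$ for $G_J$.
It is \textit{of type $\Sy$}, for a system $\Sy$ for $G$, if one can always take $\Sy'=\Sy_J$.
\end{definition}

Both notions are invariant under translation.

\section{Classification of spherical subgroups of finite groups}\label{classification}

\begin{theorem}\label{main}
For every $r$ there is a constant $C$ with the following properties.
Let $q$ be any power of a prime $p>C$, and let $\Gamma=\GG(\F_q)$ and $G$ be as in Section~\ref{finite}.
\begin{enumerate}
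\item[(i)] Let $H$ be any subgroup of $\Gamma$ with $\delta(H)>C/p$. There is a smallest Luna subgroup $K$ of $G$ containing $H$. It is $F$-stable, and
\[
O^{p'}(K^F)\subset H\subset K^F .
\]
Every $F$-stable Luna subgroup satisfying these two inclusions has identity component $K^\circ$.

\item[(ii)] Every $F$-stable Luna subgroup has a periodic spherical system, and every periodic system occurs.
Two such subgroups are conjugate under $G$ if and only if their underlying systems are isomorphic.
Those with a given periodic system form at most $C$ classes under $\Gamma$.

\item[(iii)] Let $K$ be an $F$-stable Luna subgroup and put $M=O^{p'}(K^F)$. The group $Q=K^F/M$ has an abelian subgroup of index at most $C$.
The flags in the dense $K$-orbit have density at least $1-C/p$, and each $K^F$-orbit among them has density at least $1/C$.

Let $x$ be one of these flags, and let $Q_x\subset Q$ be the image of its stabiliser. If $M\subset H\subset K^F$, the density of $xH$ lies between $\theta/C$ and $\theta$, where $\theta=|Q_x\cdot(H/M)|/|Q|$.
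\end{enumerate}
\end{theorem}

A subgroup with a large orbit is therefore given by three pieces of data: a periodic system, one of boundedly many forms of it, and a subgroup of the almost abelian group $Q$.
Part (iii) says which subgroups of $Q$ occur.
This last datum plays the role of Luna's augmentations \cite[\S6]{Lu}, which recover a complex spherical subgroup from its spherical closure.

By \eqref{gelfand} we obtain the following.

\begin{corollary}
Suppose that all multiplicities in $\C[\Gamma/H]$ are smaller than $p/(C|W|)$.
Then $O^{p'}(K^F)\subset H\subset K^F$, where $K$ is a Luna subgroup attached to a periodic spherical system.
In particular this holds for every Gelfand pair $(\Gamma,H)$ as soon as $p>C|W|$.
\end{corollary}

The algebraic part of Theorem~\ref{main} rests on the next statement, in which the bound on $p$ is independent of the number of blocks.

\begin{theorem}\label{algebraic}
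Let $G$ be a product of any number of blocks over $k$, with $p$ large.
The prime functions of a Luna subgroup form an arrangement of type $\Sy$ for a unique system $\Sy$.
This gives a bijection between conjugacy classes of Luna subgroups and isomorphism classes of spherical systems.
\end{theorem}

\begin{remark}
Simple groups, and groups such as $GL_n(q)$, are covered as follows.
Map the subgroup to the adjoint group and take its preimage in $\Gamma$. This changes $\delta$ by a bounded factor.

Our proof gives no explicit value for $C$.
It says nothing about small $p$, where there are further spherical subgroups \cite{KR15}.
We also do not decide which of the subgroups obtained give Gelfand pairs.
\end{remark}

\subsection{The list for $SL_2(q)$}
Here $S=\{\alpha_i:i\in\Z/e\}$ consists of orthogonal roots, and $\tau\alpha_i=\alpha_{i+1}$.
When $\Sigma=S$, form the graph whose vertices are the colours and in which the edge $\alpha_i$ joins the two colours it moves.
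Luna's axioms exclude double edges and force any two edges of a connected component to meet.
So the components are stars or triangles.
The periodic systems, and the groups $K^F$ up to conjugation by $GL_2(q)$, are as follows.

\begin{enumerate}
\item $\Sigma=\emptyset$, $S^p=S$. The whole group.
\item $\Sigma=\emptyset$, $S^p=\emptyset$. A Borel subgroup.
\item $\Sigma=\{2\alpha_i\}$. The normalisers of the split and non-split tori.
\item $\Sigma=\{\alpha_i+\alpha_{i+e/2}\}$, with $e$ even. The normaliser of $SL_2(q^{1/2})$.
\item $\Sigma=S$, with $e$ disjoint edges. The split or the non-split torus, according as $F^e$ fixes or exchanges the ends of an edge.
\item $\Sigma=S$, with $e/3$ triangles. The subgroup $SL_2(q^{1/3})$.
\item $\Sigma=S$, with $e_0$ stars, where $e_0$ is a proper divisor of $e$. Put $q_0=p^{e_0}$. The subgroup consists of the elements acting on the projective line by $y\mapsto ay+b$, with $a\in\F_{q_0}^\times$ and $\mathrm{Tr}_{\F_q/\F_{q_0}}(b)=0$.
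\end{enumerate}

The subgroup $H=SL_2(p)$ of $SL_2(p^4)$ has $\delta(H)\sim1/(2p)$, and it satisfies the inclusions of Theorem~\ref{main}(i) for no $K$ in this list.
So the threshold $C/p$ is optimal up to the constant.

In higher rank, Frobenius twists appear as shifts. For example, the graph of $g\mapsto g^{(p^a)}$ in $SL_2(q)\times SL_2(q)$ has $\Sigma=\{\alpha_{i+a}+\alpha'_i\}$.

\section{Proofs}\label{proofs}

We shall use an elementary remark on chains.
\textit{Any two points of an open subset $\Omega\subset G$ are joined by a chain in $\Omega$ whose consecutive terms differ in only one block.}
Indeed, starting from either point, one can replace its coordinates one after the other by those of a general point of $G$.

We shall also use the following consequence of the linkage principle \cite[II.5--6]{Ja}.
Fix a semisimple root datum and a finite set of weights. For $p$ large in terms of these, every module with weights in this set is semisimple, and its simple summands are both Weyl modules and dual Weyl modules.

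\subsection{Gluing local types}

\begin{lemma}\label{gluing}
A locally wonderful arrangement $\ff$ is of type $\Sy$ for a unique system $\Sy$.
\end{lemma}

\begin{proof}
Let $\Sy(J,g)$ be the system of $\ff_{J,g}$.
By Proposition~\ref{complex}(i), we have $\Sy(J',hg)=\Sy(J,g)_{J'}$ whenever $J'\subset J$, $|J|\leq 6$, $h\in G_J$ and $hg\in\Omega(\ff)$.
So for $|J|\leq5$, the system $\Sy(J,g)$ does not change when one block of $g$ is changed.
By the remark on chains, it is independent of $g$.

These systems are compatible with localisation.
Let $\Sigma$ be the union of their sets of roots. Define $c(D,\sigma)$ using the blocks supporting $\sigma$ and one block on which $\omega_D\neq0$.
Two such choices involve at most four blocks together, so $c$ is well defined.
By Lemma~\ref{locality} we obtain a system $\Sy$, and $\Sy(J,g)=\Sy_J$ also holds for $|J|=6$.
The same lemma gives uniqueness.
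\end{proof}

\subsection{Uniqueness}

\begin{proposition}\label{uniqueness}
Let $\ff$ be a pointed arrangement of type $\Sy$ over $k$, with stabiliser $K$.
\begin{enumerate}
\item[(i)] Every pointed arrangement of type $\Sy$ is a $B$-translate of $\ff$. Consequently $\Omega(\ff)=BK$.
\item[(ii)] The group $B\cap K$ is conjugate to $B_\Sy$ under $U$, and $K=(B\cap K)K^\circ$.
\item[(iii)] The prime $K$-functions are exactly the $f_D$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that two pointed arrangements $\ff,\ff'$ of type $\Sy$ are equal if $\ff_{J,1}=\ff'_{J,1}$ whenever $|J|\leq2$.
We prove that they agree on $G_J$ by induction on $|J|\geq3$.
Write $J=J_0\sqcup J_1$ with $|J_0|=3$, and take $y\in G_{J_1}\cap\Omega(\ff)$.
By induction, $\ff$ and $\ff'$ agree on $G_{J'}y$ for every proper subset $J'$ of $J_0$.
Thus $\ff_{J_0,y}$ and $\ff'_{J_0,y}$ are points of $Z_{\Sy_{J_0}}$ with the same localisations on pairs of blocks.
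They are equal by Proposition~\ref{complex}(iii).
So $\ff=\ff'$ on a dense subset of $G_J$.

(i) Let $\ff'$ be any pointed arrangement of type $\Sy$.
Acting by $U$ block by block, we may assume that $\ff$ and $\ff'$ are balanced.
For $|J|\leq2$, choose $t_J\in T_J$ carrying $\ff_{J,1}$ to $\ff'_{J,1}$.
By Proposition~\ref{complex}(ii), the numbers $a_\sigma=\sigma(t_J)$, for $\sigma\in\Sigma_J$, depend neither on $t_J$ nor on $J$.
Since $\Sigma$ is linearly independent, there is $t\in T$ with $\sigma(t)=a_\sigma$ for all $\sigma$.
Then $t\cdot\ff$ and $\ff'$ agree on all pairs of blocks, so they are equal.

If $g\in\Omega(\ff)$, the translate $g\cdot\ff$ is pointed of type $\Sy$. Hence $g\in BK$.

(ii) Assume that $\ff$ is balanced. An element of $B$ fixes $\ff$ if and only if it fixes every $\ff_{J,1}$ with $|J|\leq2$. Hence $B\cap K=B_\Sy$.
The $K$-orbit $B\backslash\Omega(\ff)$ is irreducible, so $K^\circ$ is transitive on it. This gives the second assertion.

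(iii) Assume again that $\ff$ is balanced, and let $\varphi$ be a $K$-function.
It does not vanish on $BK$. So, up to a scalar, $\varphi=\prod\psi^{m_\psi}$, where $\psi$ runs over the irreducible factors of $\prod f_D$.

Let $|J|\leq2$, and let $K_J$ be the stabiliser of $\ff_{J,1}$.
The irreducible factors of $\varphi|_{G_J}$ divide $\prod f_D|_{G_J}$, so $\varphi|_{G_J}$ is a $K_J^\circ$-function.
It is also an eigenvector of $B_J\cap K_J=B_{\Sy_J}$, by the surjectivity in Lemma~\ref{torsion}.
By (ii), it is a $K_J$-function.

Each $\psi$ has a non-constant restriction to some block.
By Proposition~\ref{complex}(iv), the restrictions $\psi|_{G_J}$ are squarefree and pairwise coprime, and $\prod f_D$ is squarefree.
Given two factors $\psi,\psi'$ of the same $f_D$, choose $J$ on which both are non-constant.
Since $K_J$ permutes the factors of $f_D|_{G_J}$ transitively, we get $m_\psi=m_{\psi'}$.
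Thus $\varphi$ is a monomial in the pairwise coprime functions $f_D$.
\end{proof}

\subsection{Existence}

\begin{proposition}\label{existence}
For every system $\Sy$ there is an arrangement of type $\Sy$ over $k$.
\end{proposition}

\begin{proof}
Identify $\C$ with $\overline\Q_p$. Let $\oo$ be its valuation ring, which is henselian with residue field $k$.
By smoothness, we can choose a point of $Z_{\Sy_{\{i\}}}(\oo)$ for each $i$.
We can then choose a point of $Z_{\Sy_{\{i,j\}}}(\oo)$ above each pair of these.
Proposition~\ref{complex}(iii) holds over $\C$ for any number of blocks. It provides $\ff\in Z_\Sy(\C)$ having these localisations at $1$.

Call $g\in G(\oo)$ \textit{good} if every $f_D(g)$ is a unit and $\ff_{J,g}\in Z_{\Sy_J}(\oo)$ whenever $|J|\leq2$.
By the closed immersion in (iii), the same then holds for $|J|\leq6$.
The point $1$ is good.

Let $g$ be good and $h\in G_i(\oo)$.
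The values $f_D(hg)$ lie in $\oo$, because $\ff_{\{i\},g}$ is integral.
They are all units when the reduction of $h$ lies in a certain non-empty open subset of $G_i(k)$.
Whenever they are units, $hg$ is good: apply (i) over $\oo$ to $\ff_{J\cup\{i\},g}$.

Changing the blocks one after the other, we see that the reductions of good points are Zariski dense in $G(k)$.
Write $f_D=a f$, where $a\in\C$ and $f\in\oo[G]$ has non-zero reduction.
Evaluating at a good point where $f$ is a unit shows that $a$ is a unit.
So $\ff$ has a reduction $\bar\ff$, which is a pointed arrangement over $k$.

Any $\bar g\in\Omega(\bar\ff)$ is joined to $1$ by a chain in $\Omega(\bar\ff)$.
Lifting this chain one step at a time gives a good lift of $\bar g$.
Hence $\bar\ff_{J,\bar g}\in Z_{\Sy_J}(k)$ for $|J|\leq6$.
\end{proof}

\subsection{The spherical system of an abstract subgroup}
We now attach a system to a subgroup which is only assumed to be multiplicity free at low levels.

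For $\alpha\in S$, let $\partial_\alpha$ be the derivation of $k[G]$ given by the left action of the root vector of weight $-\alpha$.
If $0\neq f\in E(\lambda)$ and $0<\langle\alpha^\vee,\lambda\rangle<p$, then
\begin{equation}\label{nondiv}
f\ \text{ does not divide }\ \partial_\alpha f .
\end{equation}
To see this, restrict $f$ to a general coset of the subgroup $SL_2$ defined by $\alpha$.
It becomes a binary form of degree $\langle\alpha^\vee,\lambda\rangle$ in the bottom row, and $\partial_\alpha$ lowers the multiplicity of each linear factor by one.

\begin{lemma}\label{two}
Let $p>\max(d,3)$, and let $H$ be multiplicity free up to level $3d+3$.
For each $\alpha\in S$, at most two prime $H$-functions of level at most $d$, up to scalars, have a weight not orthogonal to $\alpha$.
\end{lemma}

\begin{proof}
Suppose there are three, $f_1,f_2,f_3$, with weights $\lambda_j$. Put $a_j=\langle\alpha^\vee,\lambda_j\rangle$ and
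\[
w_{ij}=a_jf_j\,\partial_\alpha f_i-a_if_i\,\partial_\alpha f_j .
\]
This function is left invariant under the simple root subgroups, which generate $U$.
By \eqref{nondiv}, it is not divisible by $f_i$.
So it is an $H$-function of weight $\lambda_i+\lambda_j-\alpha$.
Now $f_3w_{12}$ and $f_1w_{23}$ have the same weight and the same character, and their level is at most $3d+3$.
Only the second is divisible by $f_1$, a contradiction.
\end{proof}

\begin{proposition}\label{recognition}
Given $r$ and $d_0\geq2$, there is an integer $d$ with the following property.
Let $p>d$, let $G$ have any number of blocks, and let $H\subset G(k)$ be multiplicity free up to level $d$.
Then the prime $H$-functions of level at most $d_0$ have level at most $2$, and they form a locally wonderful arrangement.
\end{proposition}

\begin{proof}
Suppose not, and choose a counterexample $(p_\nu,G_\nu,H_\nu)$ for each large value $d=\nu$.
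Fix a non-principal ultrafilter on the indices $\nu$.
The ultraproduct of the fields $k_\nu=\overline\F_{p_\nu}$ is isomorphic to $\C$, and we identify it with $\C$.
The ultraproduct $\mathcal R$ of the rings $k_\nu[G_\nu]$ is a domain.

In this proof, a \textit{bounded $H$-function} is an element of $\mathcal R$ given by $H_\nu$-functions whose levels are bounded independently of $\nu$.
We call it prime if its terms are prime.

Choose sets $J_\nu$ of at most six blocks.
For almost all $\nu$ they define the same root datum, so we obtain a complex group $G_J$ acting on $\mathcal R$ by left translations.
By Lemma~\ref{two}, there are finitely many bounded primes which are not $G_J$-invariant, up to scalars. Call them $f_1,\dots,f_s$.
Let $g=(g_\nu)$ be a point at which no bounded $H$-function vanishes, and normalise these functions to take the value $1$ at $g$.

\smallbreak\noindent\textit{Claim.} The functions $x\mapsto f_j(xg)$ on $G_J$ are the equations of the colours of a complex spherical subgroup of $G_J$.

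\smallbreak\noindent\textit{Step 1: a graded algebra.}
Consider sequences of functions $\varphi_\nu$ with the following three properties.
They are left eigenvectors of $B_{J^c}$, with weights of bounded level.
They are right eigenvectors of $H_\nu$.
The $G_J$-modules they generate have their weights in a fixed finite set.

The two eigencharacters define the \textit{degree} of such a sequence, an element of an ultraproduct of character groups.
These sequences span a graded $G_J$-stable subalgebra $\mathcal O\subset\mathcal R$.

For almost all $\nu$, the $G_J$-module generated by $\varphi_\nu$ is semisimple, and its highest weight vectors are $H_\nu$-functions of bounded level.
Since $H_\nu$ is multiplicity free up to level $\nu$, a normalised bounded $H$-function is determined by its degree and its $T_J$-weight. Therefore
\[
\mathcal O=\bigoplus_f V(f),
\]
where $f$ runs over the normalised bounded $H$-functions and $V(f)$ is the simple rational $G_J$-module generated by $f$.

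If a bounded $H$-function $f$ divides a homogeneous $\varphi\in\mathcal O$ in $\mathcal R$, then $\varphi/f\in\mathcal O$.
Indeed, the $B_{J^c}$-weights of the quotients are dominant and of level at most that of $\varphi$.
Also, in a domain, the convex hull of the $T_J$-weights of a product is the sum of the convex hulls for the factors.
Applying this to all left translates of $\varphi_\nu=f_\nu\cdot(\varphi_\nu/f_\nu)$ bounds the weights of the module generated by the quotient.

\smallbreak\noindent\textit{Step 2: an affine variety.}
Let $\mathcal C$ be the group of quotients of normalised $G_J$-invariant bounded $H$-functions.
Every normalised bounded $H$-function is uniquely a monomial $z f_1^{n_1}\cdots f_s^{n_s}$ with $z\in\mathcal C$.

The algebra generated by $V(f_1),\dots,V(f_s)$ has a finitely generated algebra of $U_J$-invariants, whose generators can be taken to be such monomials.
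Let $\mathcal C_0\subset\mathcal C$ be the subgroup generated by the finitely many $z$ which occur in them. Then
\[
A=\bigoplus_{z\in\mathcal C_0,\ n_j\geq0}z\,V(f_1^{n_1}\cdots f_s^{n_s})
\]
is a finitely generated graded domain.
The algebra $\mathcal O[\mathcal C]$ is a free $A$-module on representatives of $\mathcal C/\mathcal C_0$.

The grading defines an action on $X=\operatorname{Spec}A$ of a diagonalisable algebraic group $\mathsf D$, possibly disconnected, which commutes with $G_J$.
The eigenvectors of $B_J\times\mathsf D$ in $A$ are the multiples of monomials, and distinct monomials have distinct characters.
Hence this group has no non-constant rational invariant, so it has an open orbit.
The ideal of the complement contains a monomial, so this orbit is $\{f_1\cdots f_s\neq0\}$.
It contains the point $x_0\in X$ given by evaluation at $g$.

\smallbreak\noindent\textit{Step 3: its colours.}
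Let $\varphi,\varphi'\in A$ be homogeneous, with $\varphi\varphi'\in f_jA$.
After clearing invariant denominators, which are prime to $f_j$, we may view them in $\mathcal R$.
For almost all $\nu$, some irreducible factor of $f_{j,\nu}$ divides one of them, say $\varphi_\nu$.
Since $\varphi_\nu$ is an eigenvector of $H_\nu$, the whole prime $f_{j,\nu}$ divides it.
By Step~1 we have $\varphi/f_j\in\mathcal O[\mathcal C]$, and by freeness $\varphi\in f_jA$.

The radical of $f_jA$ is $\mathsf D$-stable, hence graded. So $f_jA$ is a radical ideal, and $\mathsf D$ permutes the components of its zero set transitively.
For different $j$, these zero sets have no component in common.
No component is $G_J$-stable: otherwise all of them would be, and so would $f_jA$, contrary to \eqref{nondiv}.
Thus every component meets the open orbit of $G_J\times\mathsf D$.

Let $H_J\subset G_J$ be the projection of the stabiliser of $x_0$ in $G_J\times\mathsf D$.
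The quotient of the open $(G_J\times\mathsf D)$-orbit by $\mathsf D$ is $G_J/H_J$.
By what we have shown, this space is spherical and its colours are the images of the zero sets of the $f_j$.
The orbit map is smooth, so the functions $x\mapsto f_j(xg)$ are their reduced equations. This proves the claim.

\smallbreak\noindent\textit{Step 4: conclusion.}
Up to scalars, there are finitely many $H_\nu$-functions of level at most $\nu$. So points $g$ as in the claim exist.
Given a bounded prime, apply the claim with $J_\nu$ a single block in which its level is attained.
Equations of colours have level at most $2$, so every bounded prime has level at most $2$.
It follows that for each fixed $d'$ and almost all $\nu$, every prime $H_\nu$-function of level at most $d'$ has level at most $2$.

Let $\ff_\nu$ be the arrangement of primes of level at most $2$.
For almost all $\nu$ it must fail to be locally wonderful, at some $J_\nu$ and some $g_\nu\in\Omega(\ff_\nu)$.
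No bounded $H$-function vanishes at $(g_\nu)$, so the claim applies.
It shows that the ultraproduct of the localisations $(\ff_\nu)_{J_\nu,g_\nu}$ lies in $Z_{\Sy'}(\C)$, where $\Sy'$ is the system of the spherical closure of $H_J$.
By \L o\'s's theorem, almost all of these localisations lie in $Z_{\Sy'}(k_\nu)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{algebraic}]
Let $K$ be a Luna subgroup. It is multiplicity free at all levels.
By Proposition~\ref{recognition} and Lemma~\ref{gluing}, its primes of level at most $2$ form an arrangement $\ff$ of some type $\Sy$.
The divisors defining $K$ have equations which are monomials in these primes, so $K$ is the stabiliser of $\ff$.

Conversely, by Proposition~\ref{uniqueness}, the stabiliser of an arrangement of type $\Sy$ is a Luna subgroup whose primes are exactly the members of the arrangement.
By Propositions~\ref{uniqueness} and~\ref{existence}, the arrangements of each type form exactly one $G$-orbit.
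\end{proof}

\subsection{The finite groups}
We return to the setting of Section~\ref{finite}, with $p$ large.
The next lemma relates densities to levels, uniformly in $e$.

\begin{lemma}\label{zeros}
There is a constant $C_1=C_1(r)$ with the following property. If $0\neq f\in E(\lambda)$ has level at most $d$, where $d\geq1$, its zeros in $\mathcal F$ have density at most $C_1d/p$.
\end{lemma}

\begin{proof}
The complement of the big cell has density at most $|W|/q$.
The logarithm identifies the big cell of $\GG$ with an affine space over $\F_q$, with coordinates $y=(y_1,\dots,y_l)$.
On the big cell of $G$, the function $f$ is a non-zero polynomial in $e$ groups of variables $y^{(0)},\dots,y^{(e-1)}$.
Looking at $T$-weights shows that its degree in each group is at most $C_0d$, with $C_0$ bounded. We may assume $C_0d<p$.

On $F$-fixed points we have $y_j^{(i)}=y_j^{p^i}$.
By uniqueness of expansions in base $p$, this substitution sends distinct monomials to distinct monomials.
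The result is a non-zero polynomial in $y$ of degree at most $C_0d(q-1)/(p-1)$.
By the Schwartz--Zippel lemma, it vanishes on a proportion at most $C_0d/(p-1)$ of $\F_q^l$.
\end{proof}

Let $V$ be the sum of the fundamental modules of $\GG$.
It is faithful, defined over $\F_q$ and of bounded dimension $n$. So $\Gamma\subset GL_n(\F_q)$.

\begin{proof}[Proof of Theorem~\ref{main}(ii) and (iii)]
Let $F$ act on functions by $({}^Ff)(Fx)=f(x)^p$.
The schemes $Z_\Sy$ are defined over $\Z[1/N_0]$ and compatible with isomorphisms of pinned groups.
So $F$ carries arrangements of type $\Sy$ to arrangements of type $\tau\Sy$.
If a Luna subgroup $K$ is $F$-stable, then $F$ permutes its primes, and this makes its system periodic.

Conversely, let a periodic system be given.
Then $F$ acts on the arrangements of type $\Sy$ by $(F\ff)_{FD}={}^Ff_D$, compatibly with the transitive action of $G$.
By the Lang--Steinberg theorem there is a fixed arrangement, with $F$-stable stabiliser $K$.
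The $\Gamma$-orbits of fixed arrangements correspond to the elements of $H^1(F,K/K^\circ)$.
In view of Theorem~\ref{algebraic}, part (ii) will follow from a bound on this set.

Let $\pi$ be any $F$-stable subquotient of $T_\Sigma/T_\Sigma^\circ$. We claim that
\begin{equation}\label{h1}
|H^1(F,\pi)|\leq\kappa^r .
\end{equation}
By Lemma~\ref{torsion}, the dual of $\pi$ is a subquotient of $\Lambda/\kappa\Lambda$.
This module is filtered by modules $\Lambda/\ell\Lambda$, where $\ell$ runs over the prime factors of $\kappa$ with multiplicity; we may assume $p\nmid\kappa$.
Each of them is generated by at most $r$ elements over the principal ideal domain $\F_\ell[F]$.
The same then holds for its subquotients, whose coinvariants therefore have order at most $\ell^r$.
On a finite abelian group and on its dual, the invariants and coinvariants of $F$ all have the same order. This proves \eqref{h1}.

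Let $\ff$ be the arrangement of $K$. The function $\prod f_D$ has level at most $2$.
By Lemma~\ref{zeros}, the flags in the dense orbit have density at least $1-2C_1/p\geq1/2$.
Let $Bg$ be one of them, with $g\in\Gamma$.
By Proposition~\ref{uniqueness}(ii), the $F$-equivariant projection $B\to T$ maps $B\cap gKg^{-1}$ onto $T_\Sigma$, with connected unipotent kernel.
The same proposition shows that $K/K^\circ$ is a quotient of $T_\Sigma/T_\Sigma^\circ$. Together with \eqref{h1}, this proves (ii).
It also shows that $K/K^\circ$ has order prime to $p$.

The image $T'$ of $B\cap gK^\circ g^{-1}$ in $T$ has finite index in $T_\Sigma$. It does not depend on $g$, since $K^\circ$ is transitive on the dense orbit.
So the stabilisers in $(K^\circ)^F$ of all these flags have the same order.
By Lang--Steinberg and \eqref{h1}, these flags form at most $\kappa^r$ orbits under $(K^\circ)^F$.
Each orbit therefore has density at least $1/(2\kappa^r)$.

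The assertion on $Q$ is Lemma~\ref{jordan}.
Finally, if $M\subset H\subset K^F$, then $|xH|/|xK^F|=|Q_x\cdot(H/M)|/|Q|$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(i)]
We begin by fixing the constants. Put
\[
\widetilde V=\bigoplus_{a+b\leq2n}V^{\otimes a}\otimes(V^*)^{\otimes b},
\qquad
R=\End_{\F_q}(\widetilde V)\otimes_{\F_p}k .
\]
The algebra $R$ is a product of matrix algebras $R_i$, one for each block.
The group $G$ acts on it by left multiplication, with $G_i$ acting on $R_i$.
The exterior algebra $\bigwedge R=\bigotimes_i\bigwedge R_i$ has bounded weights in each block.
So for $p$ large it is a direct sum of modules $E(\lambda)$ of level at most $d_1$, with $d_1$ bounded.

Let $j=j(n)$ be given by Lemma~\ref{jordan}. Let $d$ be given by Proposition~\ref{recognition} for $d_0=\max(2,jd_1)$.
Take $C$ larger than $C_1d$ and than all the bounds met so far.

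\smallbreak\noindent\textit{The group $K$.}
Suppose $\delta(H)>C/p$. Then $H$ is multiplicity free up to level $d$.
Indeed, given two independent $H$-functions with the same weight and character, some non-zero linear combination vanishes at a point of the largest orbit.
It then vanishes on that whole orbit, which Lemma~\ref{zeros} forbids at level at most $d$.

By Proposition~\ref{recognition} and Lemma~\ref{gluing}, the prime $H$-functions of level at most $d_0$ form an arrangement $\ff$ of some type $\Sy$.
Its stabiliser $K$ is a Luna subgroup containing $H$. It is $F$-stable, because $F$ permutes these primes.
A Luna subgroup containing $H$ is defined by $H$-functions of level at most $2$. These are monomials in the $f_D$, so that subgroup contains $K$.

\smallbreak\noindent\textit{The inclusion $O^{p'}(K^F)\subset H$.}
Put $N=O^{p'}(H)$, and let $u\in K^F$ be unipotent. Then $u\in K^\circ$, because $K/K^\circ$ has order prime to $p$.

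We first show that $u$ fixes every $N$-invariant vector of $E(\lambda)$, for $\lambda$ of level at most $d_1$.
Choose $N\subset H_0\subset H$ as in Lemma~\ref{jordan}.
Since $H_0/N$ is abelian of order prime to $p$, the space $E(\lambda)^N$ is spanned by $H_0$-functions.
Let $f$ be one of them. The product of its translates over $H/H_0$ is an $H$-function of level at most $d_0$, hence a monomial in the $f_D$.
The connected group $K^\circ$ preserves each irreducible factor of such a monomial up to a scalar.
So $f$ is a $K^\circ$-function, and $u$ fixes it.

It follows that $u$ fixes $(\bigwedge R)^N$.
We now use Chevalley's device of replacing a subspace by its determinant.
The $k$-span $R_N$ of $N$ in $R$ is stable under $N$.
Since $N$ is generated by $p$-elements, it acts trivially on the line $\det R_N\subset\bigwedge R$.
Hence $uR_N=R_N$. As $1\in R_N$, we get $u\in R_N$.

Both $u$ and $N$ lie in the $\F_p$-form $\End_{\F_q}(\widetilde V)$ of $R$. Therefore
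\[
u=\sum_{h\in N}a_h\,h\quad\text{in }\End_{\F_q}(\widetilde V),\qquad\text{with }a_h\in\F_p .
\]
By the choice of $\widetilde V$, this is the hypothesis of Proposition~\ref{nori}. So $u\in N$, as required.

\smallbreak\noindent\textit{Uniqueness of $K^\circ$.}
Let $K'$ be an $F$-stable Luna subgroup with $O^{p'}(K'^F)\subset H\subset K'^F$.
Then $K\subset K'$, and $K^F$ contains the Sylow $p$-subgroups of $K'^F$.
Comparing orders, we see that the unipotent radical of an $F$-stable Borel subgroup of $K^\circ$ is also that of an $F$-stable Borel subgroup of $K'^\circ$.

The group $O^{p'}(K'^F)\subset K$ is transitive on the $F$-stable Borel subgroups of $K'^\circ$. So $K^\circ$ contains all their unipotent radicals.
Two of these which are opposite modulo the unipotent radical of $K'^\circ$ generate a normal subgroup of $K'^\circ$ whose quotient is a torus.
Hence $K^\circ$ is normal in $K'^\circ$.

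It follows that $K'^\circ$ preserves the dense $K^\circ$-orbit. Being connected, it preserves each component of the complement.
So it stabilises $\ff$, and $K'^\circ=K^\circ$.
\end{proof}

\appendix

\section{Finite linear groups}

In this appendix, ``$p$ large'' refers to the integer $n$.

\subsection{Known results}
We use the following two theorems.

\smallbreak\noindent(G)\enspace
\cite[Theorem~A]{Gu}. A finite subgroup of $GL_m(k)$ with no non-trivial normal $p$-subgroup acts semisimply on $k^m$, provided that $p\geq m+3$.

\smallbreak\noindent(GHTT)\enspace
\cite[Proposition~7]{GHTT}. Let $\bar N\subset GL_n(k)$ be finite, generated by $p$-elements, and semisimple on $k^n$. Let $p\geq2n+2$.
Then $\bar N=\rho(\mathbf S(\F_p))$ for a simply connected semisimple $\F_p$-group $\mathbf S$ and a semisimple representation $\rho\colon\mathbf S_k\to GL_n$.
The weights $\mu$ of $\rho$ satisfy $|\langle\alpha^\vee,\mu\rangle|<p-1$ for all roots $\alpha$.

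\begin{lemma}\label{jordan}
There is an integer $j(n)$ with the following property. Every finite subgroup $H\subset GL_n(k)$ has a subgroup $H_0\supset O^{p'}(H)$ of index at most $j(n)$ such that $H_0/O^{p'}(H)$ is abelian of order prime to $p$.
\end{lemma}

\begin{proof}
By the Frattini argument and the Schur--Zassenhaus theorem, $H=O^{p'}(H)H_1$ for a subgroup $H_1$ of order prime to $p$.
This subgroup lifts to $GL_n(\C)$, where Jordan's theorem applies.
\end{proof}

\subsection{Recognising unipotent elements}
The next statement is in the spirit of \cite{No}. It places no restriction on the finite field over which the group is defined.

\begin{proposition}\label{nori}
Let $p$ be large, let $N\subset GL_n(k)$ be a finite group generated by unipotent elements, and let $u\in GL_n(k)$ be unipotent.
Suppose there are $a_h\in\F_p$ such that
\[
\Phi(u)=\sum_{h\in N}a_h\Phi(h)
\]
for every polynomial $\Phi(x)$ of degree at most $2n$ in the entries of $x$ and $x^{-1}$. Then $u\in N$.
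\end{proposition}

\begin{proof}
The hypothesis is invariant under conjugation.
It implies that a matrix-valued $\Phi$ which maps $N$ into an $\F_p$-subspace also maps $u$ into that subspace.

Using a composition series of $k^n$, we may assume that $N$ is block upper triangular with irreducible diagonal blocks, and that its entries lie in a finite field $\F$.
Then $u$ is block upper triangular too.
Write $\bar x$ for the block diagonal part of a matrix $x$.
The group $\bar N$ acts semisimply, so it has no non-trivial normal $p$-subgroup.

\smallbreak\noindent\textit{Step 1: after a conjugation, $\bar N\subset N$.}
Let $Y$ be a simple $k\bar N$-module of dimension at most $n^2$.
Apply (G) to the direct sum of $k^n$ and an extension of $k$ by $Y$. This gives $H^1(\bar N,Y)=0$.
Now $M_n(\F)\otimes_{\F_p}k$ is a sum of Frobenius twists of $M_n(k)$.
Hence $H^1(\bar N,Y)=0$ for every $\F_p\bar N$-subquotient $Y$ of $M_n(\F)$.

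Let $U_1\supset U_2\supset\cdots$ be the filtration of the block unitriangular group over $\F$ by distance from the diagonal.
Suppose that $N\cap\bar NU_i$ maps onto $\bar N$, as it does for $i=1$.
Its image in $\bar N\ltimes U_i/U_{i+1}$ meets $U_i/U_{i+1}$ in a submodule, and defines a $1$-cocycle with values in the quotient by this submodule.
This cocycle is a coboundary.
So after conjugating by an element of $U_i$, the group $N\cap\bar NU_{i+1}$ maps onto $\bar N$.
By induction we reach $N=\bar N\ltimes N_1$, where $N_1=N\cap U_1$.

\smallbreak\noindent\textit{Step 2: $\bar u^{-1}u\in N_1$.}
By the Lazard correspondence, $\log N_1$ is an $\F_p$-subspace of $M_n(k)$.
Take $\Phi(x)=\log(\overline{x^{-1}}\,x)$, with the series truncated at order $n$.
It has degree at most $2n$ and maps $N$ into $\log N_1$. Hence $\log(\bar u^{-1}u)\in\log N_1$.

\smallbreak\noindent\textit{Step 3: $\bar u\in\bar N$.}
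Apply (GHTT), and discard the $\F_p$-simple factors of $\mathbf S$ which act trivially.
Each simple summand of $\rho$ is restricted and has dimension at most $n$.
So it involves at most $n$ simple factors of $\mathbf S_k$, each of rank at most $n$, and its highest weight has level at most $n$.
For $p$ large it is therefore the reduction of a representation from a fixed finite list in characteristic zero.
In particular $\rho(\exp y)=\exp d\rho(y)$ for nilpotent $y$.

The $\F_p$-Lie algebra $\Lie(\mathbf S)(\F_p)$ is a sum of simple ideals, is generated by nilpotent elements, and has non-degenerate Killing form.
The map $d\rho$ is non-zero on each simple ideal, so it is an isomorphism onto its image $\mathfrak s$.
Thus $\mathfrak s$ is perfect, consists of block diagonal matrices, is normalised by $\bar N$, and has only inner derivations.
The exponentials of its nilpotent elements lie in $\bar N$ and generate it.

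By hypothesis $\Ad\bar u=\sum a_h\Ad\bar h$, so $\Ad\bar u$ preserves $\mathfrak s$.
The same then holds for $\operatorname{ad}(\log\bar u)=\log\Ad\bar u$.
Hence $\log\bar u=y+z$, where $y\in\mathfrak s$ and $z$ is block diagonal and commutes with $\mathfrak s$.
Then $z$ commutes with $\bar N$, so it is scalar on each block.
Its trace on each block is zero, because $\log\bar u$ is nilpotent and $\mathfrak s$ is perfect.
So $z=0$, and $\bar u=\exp y\in\bar N$.
\end{proof}

\end{document}
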